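\documentclass{amsart}
\usepackage{amssymb}
\addtocounter{section}{-1}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\La}{\mathfrak{a}}
\newcommand{\Lb}{\mathfrak{b}}
\newcommand{\Lc}{\mathfrak{c}}
\newcommand{\Le}{\mathfrak{e}}
\newcommand{\Lf}{\mathfrak{f}}
\newcommand{\Lg}{\mathfrak{g}}
\newcommand{\Lh}{\mathfrak{h}}
\newcommand{\Lk}{\mathfrak{k}}
\newcommand{\Ll}{\mathfrak{l}}
\newcommand{\Ln}{\mathfrak{n}}
\newcommand{\Lp}{\mathfrak{p}}
\newcommand{\Ls}{\mathfrak{s}}
\newcommand{\Lu}{\mathfrak{u}}
\newcommand{\Lw}{\mathfrak{w}}
\newcommand{\A}{\mathrm{A}}
\newcommand{\Iso}{\mathrm{Iso}}
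\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bS}{\mathbf{S}}

\begin{document}

\title[Isometry groups and arithmetic lattices]
{Rigid geometric structures, isometry groups, and arithmetic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact analytic manifold with a rigid analytic
$\A$-structure, such as a pseudo-Riemannian metric of any signature.
Gromov proved that $\Iso(M)$ has finitely many components if $M$ is
simply connected. We prove that the group of components is an arithmetic
lattice, up to finite index and a virtually polycyclic normal subgroup,
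(1) if $\pi_1(M)$ has subexponential growth, and (2) if $\pi_1(M)$ has no
non-abelian free subgroup and the Killing fields of $\tM$ are complete.
In particular, it is finitely presented. In case (1) we also describe the
action when the structure is unimodular: $M$ is partitioned into
infra-nilmanifolds, which $\Iso(M)$ permutes by affine maps, and the
action on the quotient preserves a distance.
\end{abstract}

\maketitle

\section{Notation and conventions}\label{S:notation}

In this paper $M$ is a connected compact real analytic manifold of
dimension $n$, and $\sigma$ is a rigid analytic geometric structure of
algebraic type ($\A$-structure) on $M$, in the sense of \cite{Gr}. Its
lift to the universal cover $\tM$ is also called $\sigma$. We write
$\Gamma=\pi_1(M)$, and $N$ for the normalizer of $\Gamma$ in $\Iso(\tM)$.
Thus $\Iso(M)=N/\Gamma$. A subscript $0$ indicates the identity component
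of a Lie group, and Gothic letters denote Lie algebras. Our main object
is the countable group
$$\Delta(M)=\Iso(M)/\Iso(M)_0=N/N_0\Gamma .$$

Let $\cK$ be the Lie algebra of Killing fields of $\tM$, and let
$\rho:\Iso(\tM)\to\Aut(\cK)$ be the action by push-forward. We identify
the Lie algebra of $\Iso(\tM)$ with the subalgebra of complete fields in
$\cK$ in such a way that $\rho(\exp v)=e^{\ad v}$. The flow of $v$ is then
$\exp(-tv)$. For a real algebraic subgroup $C$ of $\Aut(\cK)$ we put
$$\Lk_C=\{v\in\cK\mid\ad v\in\Lc\},\qquad H_C=\rho^{-1}(C),\qquad
K_C=(H_C)_0 .$$
A subspace of $\cK$ is \emph{complete} if all its elements are complete
vector fields. If $\Lk_C$ is complete, it is the Lie algebra of $K_C$.
The Zariski closures of $\rho(N)$ and $\rho(\Gamma)$ are denoted by $A$ and
$B$. Note that $B$ is normal in $A$.

Commutators are $[g,h]=ghg^{-1}h^{-1}$, and $G(x)$ is the stabilizer of a
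point $x$ in a group $G$. We call a group \emph{almost arithmetic} if some
subgroup of finite index has a homomorphism, with virtually polycyclic
kernel, onto an arithmetic subgroup of a connected semisimple
$\QQ$-group. This $\QQ$-group may be trivial.

\section{Introduction}\label{S:introduction}

\subsection{Background}

Which groups are the isometry groups of compact manifolds with rigid
geometric structures, and how do they act? D'Ambra and Gromov \cite{DG}
proposed that structures with large isometry groups should be essentially
classifiable. For simply connected $M$, Gromov \cite{Gr} proved two
general results.

\begin{itemize}
\item \emph{Gromov's finiteness theorem}: $\Delta(M)$ is finite.
\item \emph{Gromov's compactness theorem}: If $\sigma$ is unimodular, then
$\Iso(M)$ has a connected abelian normal subgroup with compact quotient.
\end{itemize}

For larger fundamental groups, most of what is known concerns
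$\Iso(M)_0$. An \cite{An} extended Gromov's centralizer and
representation theorems to a wide class of connected groups. He deduced,
among other things, that if $\sigma$ is unimodular and $\pi_1(M)$ is
virtually nilpotent, then connected split solvable groups of isometries
are nilpotent. In Lorentz signature, the Lie algebra of $\Iso(M)$ was
determined by Adams--Stuck \cite{AS} and Zeghib \cite{Ze98}.

The group $\Delta(M)$ is less understood. For a flat pseudo-Riemannian
torus it is an arithmetic group. Arithmetic groups also appear for the
classes of Lorentz manifolds studied by Zeghib \cite{Ze99} and
Piccione--Zeghib \cite{PZ}. The closest general result is due to Frances
\cite{Fr}: if the isometry group of a smooth compact Lorentz manifold has
a closed compactly generated subgroup of exponential growth, then it is
virtually a compact extension of $\mathrm{PSL}(2,\RR)$ or of a Kleinian
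group. Frances leaves open which Kleinian groups occur, and whether the
isometry group is always compactly generated. We study these two
questions for analytic structures of arbitrary type.

\subsection{The general theorem}

Our first result holds for every fundamental group, under a completeness
hypothesis. Recall that the amenable radical of a group is its largest
amenable normal subgroup.

\begin{theorem}\label{T:main}
Let $C$ be an algebraic subgroup of $\Aut(\cK)$ containing $A$, and
suppose that $\Lk_C$ is complete. Let $\Lambda=\Gamma\cap K_C$, and let $R$
be the amenable radical of $\Lambda$. Then a subgroup of finite index in
$\Delta(M)$ has a homomorphism to $\Out(\Lambda/R)$ whose kernel is almost
arithmetic.
\end{theorem}

Killing fields of $\tM$ can be incomplete even when $\pi_1(M)=\ZZ$. The
constant fields on the universal cover $\RR^n\setminus\{0\}$ of an affine
Hopf manifold, $n\ge3$, are an example. The next theorem shows that for
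nilpotent fundamental groups the fields we need are nevertheless
complete.

\begin{theorem}\label{T:complete}
\begin{itemize}
\item[(1)] The center of $\cK$ is always complete.
\item[(2)] If $\rho(\Gamma)$ is virtually nilpotent, then $\Lk_A$ is
complete.
\end{itemize}
\end{theorem}

\subsection{The arithmeticity theorem}

Together these give our main result. No invariant measure is assumed.

\begin{theorem}\label{T:arithmetic}
Suppose that either
\begin{itemize}
\item[(1)] $\pi_1(M)$ has subexponential growth (for instance, is
virtually nilpotent), or
\item[(2)] $\pi_1(M)$ has no non-abelian free subgroup (for instance, is
amenable) and $\cK$ is complete.
\end{itemize}
Then $\Iso(M)/\Iso(M)_0$ is almost arithmetic.
\end{theorem}

\begin{corollary}\label{C:arithmetic}
Under either condition of Theorem \ref{T:arithmetic}, $\Iso(M)$ is
compactly generated and $\Delta(M)$ is finitely presented. Every subgroup
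of $\Delta(M)$ is virtually polycyclic or contains a non-abelian free
group.
\end{corollary}

\begin{remark}
\begin{itemize}
\item[(1)] If $\sigma$ includes a geodesically complete linear connection or
pseudo-Riemannian metric, then $\cK$ is complete \cite[Thm.~VI.2.4]{KN}.
\item[(2)] Every arithmetic group occurs, up to commensurability. Let $\bG$
be a $\QQ$-subgroup of $\SL_n$. The flat connection on $\RR^n/\ZZ^n$, its
volume, and the constant reduction of its frame bundle to $\bG(\RR)$ form a
rigid unimodular $\A$-structure with $\Delta(M)=\bG(\ZZ)$.
\item[(3)] The algebraic type of $\sigma$ is essential. Replacing $\bG(\RR)$
by any subgroup $\Theta$ of $\SL(n,\ZZ)$ gives a rigid analytic structure
with $\Delta(M)=\Theta$. This also shows that the arithmeticity of
$\Out(\Gamma)$ for polycyclic $\Gamma$, due to Baues and Grunewald
\cite{BG}, does not suffice for Theorem \ref{T:arithmetic}.
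\item[(4)] We do not prove that $\Delta(M)$ is almost arithmetic for every
$M$. For complete $\cK$, Theorem \ref{T:main} leaves open only the image
in $\Out(\Lambda/R)$, and we know no example where it is infinite. We also
do not know whether completeness is needed in Theorem
\ref{T:arithmetic}(2).
\end{itemize}
\end{remark}

\subsection{Unimodular structures}

In the unimodular case we can describe the action as well as the group.
This gives a form of the classification proposed in \cite{DG} for
fundamental groups of subexponential growth. A map between
infra-nilmanifolds is called \emph{affine} if it lifts to an isomorphism
of the covering nilpotent Lie groups followed by a left translation.

\begin{theorem}\label{T:action}
Suppose that $\sigma$ is unimodular and $\pi_1(M)$ has subexponential
growth. Then $\Iso(\tM)$ has a closed connected nilpotent subgroup $W$,
normalized by $N$, in which $\Gamma\cap W$ is cocompact, and for which the
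following hold. Put $X=\Gamma W\backslash\tM$.
\begin{itemize}
\item[(1)] The fibers of $M\to X$ are infra-nilmanifolds, and every
isometry of $M$ maps fibers to fibers by affine maps.
\item[(2)] The topology of the compact space $X$ is defined by an
$\Iso(M)$-invariant distance.
\end{itemize}
\end{theorem}

Gromov's open dense orbit theorem gives local homogeneity on an open
dense set as soon as $\Iso(M)$ has a dense orbit. In our setting the
conclusion holds everywhere.

\begin{corollary}\label{C:action}
Let $M$ be as in Theorem \ref{T:action}.
\begin{itemize}
\item[(1)] If $\Iso(M)$ has a dense orbit, then $\Iso(\tM)$ is transitive
on $\tM$.
\item[(2)] If some isometry of $M$ is topologically mixing, then $M$ is an
infra-nilmanifold and all its isometries are affine.
\end{itemize}
\end{corollary}

\subsection{The main idea in the proof}

To show that a Zariski dense group of isometries is a lattice, one must
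produce new isometries. We obtain them by integrating Killing fields on
$\tM$ and recognizing which of the resulting maps normalize $\Gamma$.

The geometric input is Lemma \ref{L:finite}: the local isometries from a
point into a compact set form finitely many families under Killing flows.
This is the mechanism behind Gromov's finiteness theorem \cite{Gr}; see
also \cite{Mc,Me} for Cartan geometries. We need a version in which the
action on $\cK$ lies in a given algebraic group, and for this we use the
geometric structure defined by the jets of Killing fields, as in
\cite{An,Gr}. The lemma implies that central Killing fields have bounded
speed along each trajectory. For nilpotent monodromy, completeness then
passes up a central series. This induction is in the spirit of the work
of Fried, Goldman and Hirsch on affine manifolds \cite{FGH}.

The algebraic input is Proposition \ref{P:normalizer}. On the perfect
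part of the relevant Lie group, the commutators with generators of
$\Gamma$ define an affine action on a nilpotent Lie group. Normalizing
$\Gamma$ becomes the condition of preserving a lattice in that group,
which is an arithmetic condition.

For Theorem \ref{T:action} we add the Borel density theorem and the
discompact radical, which play a similar role in \cite{An}.

\subsection{Organization of the paper}

Sections \ref{S:auxiliary} and \ref{S:review} collect what we use from Lie
theory and from Gromov's theory. Section \ref{S:finite} contains the
finiteness lemma, and Section \ref{S:complete} the proof of Theorem
\ref{T:complete}. Section \ref{S:normalizer} treats normalizers in Lie
groups. Theorems \ref{T:main} and \ref{T:arithmetic} are proved in Section
\ref{S:proof1}, and Theorem \ref{T:action} in Section \ref{S:proof2}.

\section{Auxiliary results}\label{S:auxiliary}

\subsection{Algebraic and nilpotent groups}

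We use the following standard facts.

\begin{itemize}
\item[(F1)] Let $H$ be a connected Lie subgroup of $\GL(d,\RR)$. The Lie
algebra of its Zariski closure has the same derived algebra as $\Lh$, and
equals $\Lh$ if $\Lh$ is perfect. If a linear group has Zariski connected
closure with Lie algebra $\Le$, then its commutator subgroup has Zariski
connected closure with Lie algebra $[\Le,\Le]$. See
\cite[Sects.~2 and 7]{Bo}.

\item[(F2)] Let $\Theta$ be a discrete subgroup of a simply connected
nilpotent Lie group. The smallest connected Lie subgroup $Y$ containing
$\Theta$, called its \emph{Malcev closure}, is closed, and $Y/\Theta$ is
compact. The lattice $\Theta$ defines $\QQ$-structures on $Y$ and $\Aut(Y)$
for which $\Theta$ and its stabilizer in $\Aut(Y)$ are arithmetic. See
\cite[Ch.~II]{Ra} and \cite[Ch.~6]{Se}.

\item[(F3)] Surjective morphisms of $\QQ$-groups send arithmetic subgroups
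to arithmetic subgroups. An arithmetic subgroup of a semisimple
$\QQ$-group is a lattice in the group of real points. See
\cite[Ch.~4]{PR}.

\item[(F4)] A linear group in characteristic $0$ without non-abelian free
subgroups is virtually solvable. If it is finitely generated and of
subexponential growth, it is virtually nilpotent. See \cite{Ti}.

\item[(F5)] A real algebraic group $G$ has a smallest cocompact normal
algebraic subgroup $D$, its \emph{discompact radical} \cite{Sh}. Let $C$ be
an algebraic subgroup and $\mu$ a probability measure on $G/C$. The
stabilizer of $\mu$ is algebraic, and the pointwise stabilizer of the
support of $\mu$ is a cocompact normal algebraic subgroup of it
\cite[Cor.~2.6]{Da}. Hence $D\subset C$ if a Zariski dense subgroup of $G$
preserves $\mu$.
\end{itemize}

We also recall that a semialgebraic subgroup of $\GL(d,\RR)$ has the same
dimension as its Zariski closure. It is therefore open in that closure,
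and in particular closed.

\begin{lemma}\label{L:solvable}
Let $D$ be a closed virtually solvable subgroup of a connected Lie group
$K$. Then $D/D_0$ is virtually polycyclic.
\end{lemma}

\begin{proof}
For solvable $K$ this is a theorem of Mostow \cite[Ch.~III]{Ra}. In
general, let $S$ be the quotient of $K$ by its radical. After passing to a
subgroup of finite index, we may assume that the image of $D$ in $\Ad(S)$
lies in the identity component of its Zariski closure, which is solvable.
Let $K'$ be the preimage of this component in $K$. Then $K'_0$ is solvable,
and $K'/K'_0$ is a quotient of the center of $S$, hence is finitely
generated abelian. Now apply Mostow's theorem to $D\cap K'_0$.
\end{proof}

\subsection{Measures on orbits}

If a discrete group $\Theta$ acts freely and properly on a space $O$ and
preserves a measure $\nu$, we write $\nu(\Theta\backslash O)$ for the
measure of a fundamental domain.

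\begin{lemma}\label{L:measure}
Suppose that $\sigma$ is unimodular. Let $H$ be a second countable closed
subgroup of $\Iso(\tM)$ which contains $\Gamma$ and has locally closed
orbits. Then for almost every $x\in\tM$ the orbit $Hx$ carries an
$H$-invariant measure $\nu$ with $\nu(\Gamma\backslash Hx)=1$.
\end{lemma}

\begin{proof}
Since the orbits are locally closed, they are the nonempty fibers of a
Borel map $q:\tM\to[0,1]$ \cite[Sect.~2.1]{Zi}. This map descends to $M$.
Disintegrate the volume of $M$ into probability measures on the fibers,
and lift these to $\Gamma$-invariant Radon measures $\nu_t$ on $\tM$. The
$\nu_t$ disintegrate the volume of $\tM$. Both that volume and $q$ are
$H$-invariant. By uniqueness of the disintegration, almost every $\nu_t$ is
invariant under a given countable dense subgroup of $H$, and hence under
$H$.
\end{proof}

\begin{lemma}\label{L:covolume}
Let a unimodular Lie group $W$ act properly on a manifold $O$, preserving
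a $\sigma$-finite measure $\nu$, and let $E\subset O$ be a $W$-invariant
Borel set. If two lattices $\Theta,\Theta'$ of $W$ act freely and have the
same covolume, then $\nu(\Theta\backslash E)=\nu(\Theta'\backslash E)$.
\end{lemma}

\begin{proof}
By properness there is a continuous $f\ge0$ with $\int_Wf(wy)\,dw=1$ for
all $y\in O$. Let $\Omega$ be a fundamental domain for $W/\Theta$. Then
\begin{align*}
\operatorname{vol}(\Omega)\int_Ef\,d\nu
&=\int_\Omega\int_Ef(wy)\,d\nu(y)\,dw\\
&=\int_{\Theta\backslash E}\int_Wf(wy)\,dw\,d\nu(y)
=\nu(\Theta\backslash E).\qedhere
\end{align*}
\end{proof}

\section{Review of geometric structures}\label{S:review}

We follow the notation of \cite{An}. Let $F^k(\tM)$ be the bundle of
frames of order $k$, with structure group $\GL^k(n)$. The structure
$\sigma$ is an equivariant analytic map from some $F^r(\tM)$ to a real
algebraic manifold $V$ with a regular action of $\GL^r(n)$. For $k\ge r$ it
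prolongs to an $\A$-structure
$$\sigma^{k-r}:F^k(\tM)\to J^{k-r}_n(V),$$
which is invariant under all local isometries. A unimodular structure
defines a positive volume density which all isometries preserve.

The lift of a vector field $v$ to $F^k(\tM)$ is denoted by $v^{(k)}$. It
vanishes at a frame over $x$ exactly when $j^k_xv=0$.

\begin{theorem}[Gromov]\label{T:Gromov}
\begin{itemize}
\item[(1)] $\Iso(\tM)$ is a Lie group acting analytically, and $\cK$ is
finite-dimensional.
\item[(2)] There is $i\ge r$ such that germs of isometries and of Killing
fields at any point are determined by their $i$-jets.
\item[(3)] Every germ of a Killing field on $\tM$ extends to a unique
element of $\cK$.
\item[(4)] For every $x\in\tM$ there is $k>i$ such that every infinitesimal
Killing field of order $k$ at $x$ is the jet of a Killing field. That is,
for $\beta\in F^k(\tM)$ over $x$,
$$\ker d_\beta\sigma^{k-r}=\{v^{(k)}(\beta)\mid v\in\cK\}.$$
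\end{itemize}
\end{theorem}

See \cite[Sects.~1.5--1.7]{Gr}, and \cite{CQ} for a detailed treatment.
Part (4) is Gromov's Frobenius theorem; for Cartan geometries it is also
proved in \cite{Me}.

By (3), every germ $\varphi$ of a local isometry of $\tM$ induces an
automorphism $\rho(\varphi)$ of $\cK$, compatibly with composition. A germ
of the time $t$ flow of $v\in\cK$ induces $e^{-t\ad v}$.

Let $\Vect^i_0(\RR^n)$ be the space of $i$-jets at $0$ of vector fields. For
$k>i$, reading the jets of Killing fields in a frame defines an analytic
$\A$-structure
$$\tau:F^k(\tM)\to\Hom(\cK,\Vect^i_0(\RR^n)),\qquad
\tau(\beta)v=\beta_*^{-1}(j^i_yv),$$
where $y$ is the base point of $\beta$. Each $\tau(\beta)$ is injective by (2)
and (3). For a local isometry $\varphi$ defined at $y$ we have
\begin{equation}\label{E:tau}
\tau(\varphi\beta)=\tau(\beta)\circ\rho(\varphi)^{-1}.
\end{equation}

\section{Families of local isometries}\label{S:finite}

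Fix an algebraic subgroup $C\subset\Aut(\cK)$ and a point $x\in\tM$. Choose
$k$ as in Theorem \ref{T:Gromov}(4), and a frame $\beta_0\in F^k(\tM)$ over
$x$. Call two frames \emph{$C$-equivalent} if they are joined by a finite
chain of trajectories of fields $v^{(k)}$ with $v\in\Lk_C$. Let $\Sigma$ be
the set of $\beta\in F^k(\tM)$ such that
$$\sigma^{k-r}(\beta)=\sigma^{k-r}(\beta_0),\qquad
\dim\ker d_\beta\sigma^{k-r}=\dim\cK,\qquad
\tau(\beta)\in\tau(\beta_0)\circ C .$$
By \eqref{E:tau}, $\Sigma$ contains $\varphi\beta_0$ for every germ of a local
isometry $\varphi$ at $x$ with $\rho(\varphi)\in C$.

A \emph{box} is an open coordinate cube whose closure lies in the domain
of an analytic chart. \emph{Definable} means definable in the o-minimal
structure $\RR_{\mathrm{an}}$ generated by the semialgebraic sets and the
restrictions of analytic functions to compact cubes \cite{DM}. Projections
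of definable sets are definable. A definable set has finitely many
connected components, each of them definable, and it contains a subset
which is open and dense in its closure.

\begin{lemma}\label{L:finite}
\begin{itemize}
\item[(1)] Each $C$-equivalence class meets $\Sigma$ in an open subset of
$\Sigma$.
\item[(2)] The part of $\Sigma$ over a box is definable, and the part over a
point is semialgebraic.
\item[(3)] The part of $\Sigma$ over a compact subset of $\tM$ meets only
finitely many $C$-equivalence classes.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Let $\beta\in\Sigma$. By the rank condition and the implicit function
theorem, the level set of $\sigma^{k-r}$ through $\beta$ is contained, near
$\beta$, in a submanifold of dimension $\dim\cK$. For small $v\in\cK$, let
$e(v)$ be the image of $\beta$ under the time one flow of $v^{(k)}$. The map
$e$ is an immersion at $0$ and takes values in the level set. So it
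parametrizes a neighborhood of $\beta$ in the level set.

By \eqref{E:tau}, $\tau(e(v))=\tau(\beta)\circ e^{\ad v}$. As $\tau(\beta)$ is
injective, $e(v)\in\Sigma$ implies $e^{\ad v}\in C$. For small $v$ this gives
$v\in\Lk_C$. Thus all points of $\Sigma$ near $\beta$ are $C$-equivalent to
$\beta$.

(2) A chart trivializes the frame bundle. In this trivialization both
$\sigma^{k-r}$ and $\tau$ have the form $(y,\alpha)\mapsto\alpha^{-1}s(y)$,
where $s$ is analytic near the closure of the box and $\GL^k(n)$ acts
regularly. So these maps and their derivatives are definable, and they are
semialgebraic for fixed $y$. The set $\tau(\beta_0)\circ C$ is
semialgebraic. This proves (2).

(3) Cover the compact set by finitely many boxes. By (2), $\Sigma$ has
finitely many components over each box. By (1), each component lies in one
class.
\end{proof}

\begin{proposition}\label{P:orbits}
Suppose that $B\subset C$ and that $\Lk_C$ is complete.
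\begin{itemize}
\item[(1)] $\Gamma K_C$ has finite index in $H_C$. In particular, $H_C$ is
second countable.
\item[(2)] The orbits of $H_C$ in $\tM$ are locally closed.
\item[(3)] Every stabilizer $L=H_C(x)$ has finitely many components, and
$\rho(L)$ is semialgebraic.
\end{itemize}
\end{proposition}

\begin{proof}
Since $\Lk_C$ is complete, the $C$-equivalence classes are the $K_C$-orbits.
The group $H_C$ acts freely on $F^k(\tM)$ by Theorem \ref{T:Gromov}(2). The
set $H_C\beta_0$ lies in $\Sigma$ and is a union of classes. By Lemma
\ref{L:finite}(1) it is open and closed in $\Sigma$.

(1) Choose a compact set $\Omega$ with $\Gamma\Omega=\tM$. Every coset
$\Gamma h\subset H_C$ contains an element sending $x$ into $\Omega$. By Lemma
\ref{L:finite}(3), all such elements lie in finitely many cosets $K_Ch_j$.
So $H_C=\bigcup_j\Gamma K_Ch_j$.

(2) Over a box containing $x$, the set $H_C\beta_0$ is a union of components
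of a definable set. Its projection, which is the intersection of $H_Cx$
with the box, is therefore definable. So $H_Cx$ is locally closed at one of
its points, and by homogeneity at all of them.

(3) The set $L\beta_0$ is a union of components of the fiber of $\Sigma$ over
$x$, so it is semialgebraic. Taking $k$-jets thus identifies $L$ with a
semialgebraic subgroup of $\GL^k(n)$. By \eqref{E:tau}, $\rho$ is a
semialgebraic map on this subgroup.
\end{proof}

\section{Complete Killing fields}\label{S:complete}

\begin{proof}[Proof of Theorem \ref{T:complete}(1)]
Fix a $\Gamma$-invariant Riemannian metric on $\tM$, which is necessarily
complete, and a compact set $\Omega$ with $\Gamma\Omega=\tM$. Let $z$ be
central in $\cK$ and let $x\in\tM$. For $t$ in the maximal interval of
existence, let $\varphi_t$ be the germ at $x$ of the time $t$ flow of $z$.
Then $\rho(\varphi_t)=1$. Choose $\gamma_t\in\Gamma$ with
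$\gamma_t\varphi_t(x)\in\Omega$.

Apply Lemma \ref{L:finite}(3) with $C=\Aut(\cK)$. The frames
$\gamma_t\varphi_t\beta_0$ lie in finitely many classes. If the frames at
times $s$ and $t$ lie in the same class, then \eqref{E:tau} shows that
$\rho(\gamma_t)\rho(\gamma_s)^{-1}$ is a product of automorphisms
$e^{\ad v}$. These fix the center of $\cK$ pointwise, so
$\rho(\gamma_t)z=\rho(\gamma_s)z$. Hence the fields $\rho(\gamma_t)z$ form a
finite set, and
$$\|z(\varphi_t(x))\|=\|(\rho(\gamma_t)z)(\gamma_t\varphi_t(x))\|$$
is bounded in $t$. A trajectory of bounded speed is defined for all time.
\end{proof}

\begin{lemma}\label{L:extension}
Let $\Ln$ be a complete subalgebra of $\cK$, and let $\Gamma'$ have finite
index in $\Gamma$. If $v\in\cK$ satisfies $[v,\Ln]\subset\Ln$ and
$\rho(\gamma)v-v\in\Ln$ for all $\gamma\in\Gamma'$, then $v$ is complete.
\end{lemma}

\begin{proof}
Let $w\in\Ln$. We first show that the trajectory of $v+w$ through a point
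exists at least as long as that of $v$. Put
$\xi_t=e^{-t\ad(v+w)}w\in\Ln$. Since $\Ln$ lies in the Lie algebra of
$\Iso(\tM)$, the time-dependent field $\xi_t$ generates a path of isometries
$g_t$, defined for all $t$, with $g_0=1$. Both $\rho(g_t)v$ and $v+w-\xi_t$
solve the linear equation
$$u'=-[\xi_t,u],\qquad u(0)=v$$
in $\cK$, so they are equal. If $c(t)$ is a trajectory of $v$, the velocity of
$g_t(c(t))$ is therefore the value of $\xi_t+\rho(g_t)v=v+w$. This proves the
assertion.

Choose a compact $\Omega$ with $\Gamma'\Omega=\tM$, and $\epsilon>0$ such that
trajectories of $v$ starting in $\Omega$ exist for $|t|<\epsilon$. By the first
part, the same $\epsilon$ works for $\rho(\gamma^{-1})v$ whenever
$\gamma\in\Gamma'$. So it works for $v$ on every $\gamma\Omega$. A vector field
with a uniform time of existence is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:complete}(2)]
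The Zariski identity component $B^\circ$ of $B$ is nilpotent. It is
therefore the product of a central algebraic torus and a unipotent group
$U$, and both factors are normalized by $A$. By the rigidity of tori, the
first factor is central in the Zariski identity component of $A$, so it acts
trivially on $\La$.

Let $\Lu=\Lu_1\supset\dots\supset\Lu_s=0$ be the lower central series of
$\Lu$, and put $\Lu_0=\La$. The $\Lu_j$ are ideals of $\La$, and
$(\Ad(b)-1)\Lu_j\subset\Lu_{j+1}$ for $b\in B^\circ$ and $j<s$. Set
$$\Ln_j=\{v\in\cK\mid\ad v\in\Lu_j\},\qquad
\Gamma'=\Gamma\cap\rho^{-1}(B^\circ).$$
The $\Ln_j$ are ideals of $\Ln_0=\Lk_A$, and
$(\rho(\gamma)-1)\Ln_j\subset\Ln_{j+1}$ for $\gamma\in\Gamma'$. The last term
$\Ln_s$ is the center of $\cK$, which is complete by part (1). Lemma
\ref{L:extension} now shows in turn that $\Ln_{s-1},\dots,\Ln_0$ are complete.
\end{proof}

\section{Normalizers in Lie groups}\label{S:normalizer}

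This section does not involve the geometric structure.

\begin{proposition}\label{P:normalizer}
Let $H$ be a Lie group, $K=H_0$, and let $\Gamma$ be a finitely generated
subgroup of $H$. Let $R\subset\Gamma\cap K$ be a discrete virtually solvable
group which is normal in $\Gamma$. Put
$$P=\{h\in K\mid hRh^{-1}=R,\ [h,\gamma]\in R\text{ for all }
\gamma\in\Gamma\}.$$
Then $P/P_0R$ is almost arithmetic.
\end{proposition}

\begin{proof}
The set $P$ is a closed subgroup of $K$. It contains $R$ and is normalized by
$\Gamma$. Since $R$ is discrete, $\Lp$ is the space of $\Gamma$-fixed vectors
in $\Lk$.

\emph{Step 1: a perfect Lie group.}
Let $\Le$ be the Lie algebra of the Zariski closure of $\Ad(P)$ in
$\Aut(\Lk)$, and let $\Le^\infty$ be the last term of its derived series. By
(F1), $\Le^\infty\subset\ad\Lk$. Let $\Lg$ be the derived algebra of
$\ad^{-1}(\Le^\infty)\subset\Lk$. This preimage is a central extension of a
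perfect algebra, so $\Lg$ is perfect and $\ad\Lg=\Le^\infty$. The algebra $\Lg$
is invariant under $P$ and $\Gamma$. Being perfect, it has a nilpotent radical
$\Lu$.

Let $G$ be the simply connected group with Lie algebra $\Lg$. Its radical $U$
is closed, simply connected and nilpotent. The group $\Gamma$ acts on $G$ by
automorphisms, and the natural homomorphism $p:G\to K$ is equivariant. Put
$$Q=p^{-1}(P),\qquad c_\gamma(g)=g\,\gamma(g)^{-1}\quad
(g\in G,\ \gamma\in\Gamma).$$
Then $p(c_\gamma(g))=[p(g),\gamma]$.

\emph{Step 2: density.} We claim that
\begin{equation}\label{E:dense}
\alpha(Q)\text{ is Zariski dense in }\alpha(G)
\text{ for every linear representation }\alpha\text{ of }G .
\end{equation}
Take a subgroup of finite index in $P$ whose adjoint image has Zariski
connected closure. By (F1), the adjoint image of a sufficiently late term of
its derived series has Zariski connected closure with Lie algebra
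$\Le^\infty$. The Lie identity component of this closure is $\Ad(p(G))$. So a
subgroup of finite index in that term lies in the product of $p(G)$ and the
center of $K$. The commutator subgroup of this subgroup lies in
$p(G)\cap P=p(Q)$, and its adjoint image still has the same Zariski closure.
Restricting to $\Lg$ proves \eqref{E:dense} for the adjoint representation of
$G$.

For general $\alpha$, let $\Lh'\subset\Lh$ be the Lie algebras of the Zariski
closures of the images of $Q$ and $G$ under $\alpha\oplus\Ad$. By (F1), $\Lh$ is
the image of $\Lg$. So it is a perfect central extension of the adjoint
algebra of $\Lg$, and $\Lh'$ maps onto that adjoint algebra. Hence
$\Lh=[\Lh,\Lh]=[\Lh',\Lh']\subset\Lh'$, which proves \eqref{E:dense}.

We record a consequence.
\begin{itemize}
\item[$(*)$] If $\Ls$ is a semisimple quotient of $\Lg$, then every virtually
solvable subgroup of $\Aut(\Ls)$ normalized by $Q$ is trivial.
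\end{itemize}
Indeed, by \eqref{E:dense} its Zariski closure is normalized by $G$. The Lie
algebra of this closure is a solvable ideal of $\ad\Ls$, so the closure is
finite. It is then centralized by the connected group $G$. An automorphism of
$\Ls$ commuting with $\ad\Ls$ is the identity.

\emph{Step 3: the commutators lie in a nilpotent group with a lattice.}
The subgroup $p^{-1}(R)$ of $G$ is discrete, virtually solvable, and
normalized by $Q$. By $(*)$ it acts trivially on $\Lg/\Lu$. It contains
$c_\gamma(g)$ for all $g\in Q$. So on $\Lg/\Lu$ each $\gamma\in\Gamma$ commutes
with $Q$, hence with $G$, and is therefore the identity. Thus
$c_\gamma(G)\subset U$.

Let $\Theta=p^{-1}(R)\cap U$, and let $Y$ be its Malcev closure in $U$. Both
are invariant under $\Gamma$ and normalized by $Q$. By \eqref{E:dense}, $Y$ is
normal in $G$. For $g\in Q$ we have $c_\gamma(g)\in\Theta$. So $\gamma$ commutes
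with $Q$, and hence with $G$, on $\Lg/\mathfrak y$. This means that
$\gamma-1$ maps $\Lg/\mathfrak y$ into its center. Then $\gamma$ fixes all
brackets in $\Lg/\mathfrak y$. As this algebra is perfect, $\gamma$ acts
trivially on it. We conclude that
$$c_\gamma(G)\subset Y\qquad\text{for all }\gamma\in\Gamma .$$

\emph{Step 4: an affine action.}
Let $\gamma_1,\dots,\gamma_m$ generate $\Gamma$, with $m\ge1$. By Step 3, $G$
acts on $Y^m$ by
$$g\cdot(y_j)_j=\bigl(g\,y_j\,\gamma_j(g)^{-1}\bigr)_j
=\bigl(gy_jg^{-1}\,c_{\gamma_j}(g)\bigr)_j .$$
The maps $(y_j)\mapsto(a(y_j)c_j)$, with $a\in\Aut(Y)$ and $c_j\in Y$, form a
semidirect product of $\Aut(Y)$ and $Y^m$. By (F2) this is the group of real
points of a $\QQ$-group $\bF$, and the stabilizer $\Phi$ of $\Theta^m$ is an
arithmetic subgroup of $\bF$. The action is a homomorphism
$\alpha:G\to\bF(\RR)$. We claim that
\begin{equation}\label{E:Q}
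Q=\alpha^{-1}(\Phi).
\end{equation}
Step 3 gives $\alpha(Q)\subset\Phi$. Conversely, let $\alpha(g)\in\Phi$. Then
$c_{\gamma_j}(g)\in\Theta$ for each $j$. So the coset $\Theta g$ is fixed by the
generators, and hence by $\Gamma$. It follows that $[p(g),\gamma]\in R$ for all
$\gamma\in\Gamma$. Taking $\gamma\in R$ gives $p(g)Rp(g)^{-1}\subset R$. The same
applies to $g^{-1}$, so $p(g)\in P$. This proves \eqref{E:Q}.

Let $\bG\subset\bF$ be the Zariski closure of $\alpha(G)$. By \eqref{E:dense} it
has a Zariski dense set of rational points, so it is defined over $\QQ$. By
(F1), $\alpha(G)=\bG(\RR)_0$. Hence \eqref{E:Q} shows that
$\alpha(Q)=\Phi\cap\bG(\RR)_0$ is an arithmetic subgroup of $\bG$.

\emph{Step 5: the arithmetic quotient.}
An element of $\ker\alpha$ is fixed by $\Gamma$. Conversely, an element of $G$
fixed by $\Gamma$ commutes with $\Theta$, since $p(\Theta)\subset\Gamma$. It then
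commutes with $Y$, and so lies in $\ker\alpha$. Therefore the ideal
$\Lf=\ker d\alpha$ equals $\Lg\cap\Lp$, and is $P$-invariant. We obtain a
homomorphism
$$\psi:P\to\Aut(\Ls),\qquad\Ls=\Lg/(\Lu+\Lf).$$
Here $\Ls$ is the Lie algebra of $\bS(\RR)$, where the $\QQ$-group $\bS$ is the
adjoint semisimple quotient of $\bG$. The group $\Psi=\psi(p(Q))$ is the image
of $\alpha(Q)$ in $\bS$. By (F3) it is arithmetic and is a lattice in
$\Aut(\Ls)$. It is also Zariski dense in $\bS$.

Since $p(Q)=P\cap p(G)$ is normal in $P$, the group $\psi(P)$ normalizes $\Psi$.
The normalizer of $\Psi$ in $\Aut(\Ls)$ is closed, and its identity component
centralizes $\Psi$, so it is discrete. Hence $\psi(P)$ is discrete and contains
the lattice $\Psi$ with finite index. In particular $\psi(P_0)=1$. Also
$\psi(R)=1$ by $(*)$.

\emph{Step 6: the kernel.}
It remains to show that $\ker\psi/P_0$ is virtually polycyclic. Write
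$\Lg/\Lu=\Ls\oplus\Ls'$, where $\Ls'$ is the image of $\Lf$. The group $\ker\psi$
acts trivially on the first ideal. Every inner automorphism of $\Ls'$ is
induced by $P_0$, because $\Lf\subset\Lp$. Let $P'$ be the kernel of the action
of $P$ on $\Lg/\Lu$. Since $\Aut(\Ls')$ has finitely many components, $P_0P'$
has finite index in $\ker\psi$.

Let $\Le'\subset\Le$ be the Lie algebra of the Zariski closure of $\Ad(P')$. It
acts trivially on $\Lg/\Lu$, which is the quotient of $\Le^\infty$ by its
radical. So $\Le'\cap\Le^\infty$ is solvable. As $\Le/\Le^\infty$ is solvable, so
is $\Le'$. Thus $P'$ is a closed virtually solvable subgroup of $K$. By Lemma
\ref{L:solvable}, $P'/P'_0$ is virtually polycyclic, and so is its quotient
$P_0P'/P_0$.
\end{proof}

\section{Proofs of Theorems \ref{T:main} and \ref{T:arithmetic}}\label{S:proof1}

\begin{proof}[Proof of Theorem \ref{T:main}]
Write $K=K_C$. We have $N\subset H_C$ and $N_0\subset K$. By Proposition
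\ref{P:orbits}(1), $\Gamma(N\cap K)$ has finite index in $N$. So
$$\Delta'=(N\cap K)/N_0\Lambda$$
is a subgroup of finite index in $\Delta(M)$.

The groups $\Lambda$ and $R$ are normal in $N$. By (F4), the adjoint image of
$R$ is virtually solvable. Since $K$ is connected, $R$ is a central extension
of this image, so it is virtually solvable too.

Conjugation defines a homomorphism $\Delta'\to\Out(\Lambda/R)$. Let $P$ be the
group of elements of $N\cap K$ which act trivially on $\Lambda/R$. The center of
$\Lambda/R$ is trivial by the maximality of $R$, so $P\cap\Lambda=R$. Also
$P_0=N_0$. The kernel of our homomorphism is therefore
$$P\Lambda/N_0\Lambda\cong P/P_0R .$$

We check that $P$ is the group of Proposition \ref{P:normalizer}, for $H=H_C$.
Both $P$ and $\Gamma$ are normal in $N$, so $[P,\Gamma]\subset P\cap\Gamma=R$.
Conversely, suppose that $h\in K$ normalizes $R$ and $[h,\Gamma]\subset R$. Then
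conjugation by $h$ preserves every coset of $R$ in $\Gamma$, so $h\in P$.
Proposition \ref{P:normalizer} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:arithmetic}]
In case (1), $\rho(\Gamma)$ is virtually nilpotent by (F4). So $\Lk_A$ is
complete by Theorem \ref{T:complete}, and we take $C=A$. In case (2) we take
$C=\Aut(\cK)$.

In both cases $\Lambda$ lies in a connected Lie group and has no non-abelian
free subgroup. Applying (F4) to its adjoint image shows that it is virtually
solvable. Hence $\Lambda=R$, and Theorem \ref{T:main} gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:arithmetic}]
Arithmetic groups \cite[Ch.~4]{PR} and virtually polycyclic groups are finitely
presented. Hence so is $\Delta(M)$. A Lie group with a finitely generated
component group is compactly generated. The last assertion follows from (F4)
and Malcev's theorem that solvable subgroups of $\GL(d,\ZZ)$ are polycyclic
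\cite[Ch.~2]{Se}.
\end{proof}

\section{Proof of Theorem \ref{T:action}}\label{S:proof2}

Assume the hypotheses of Theorem \ref{T:action}. By (F4) and Theorem
\ref{T:complete}, $\Lk_A$ is complete. So Proposition \ref{P:orbits} and Lemma
\ref{L:measure} apply to $H_C$ for every algebraic group $C$ with
$B\subset C\subset A$.

The algebra $\Lk_B$ is a central extension of a subalgebra of $\Lb$, so $K_B$ is
a connected nilpotent Lie group. Its unique maximal compact subgroup $T$ is a
central torus, and $K_B/T$ is simply connected. Put $\Gamma_1=\Gamma\cap K_B$.
We define $W\subset K_B$ to be the preimage of the Malcev closure of
$\Gamma_1T/T$.

The group $W$ is closed, connected and normalized by $N$, and $\Gamma_1$ is a
cocompact lattice in it. Hence $W$ and $\Gamma W$ act properly on $\tM$. In
particular $W\backslash\tM$ is Hausdorff, and $X$ is compact and metrizable.
The subspace $\Lw\subset\cK$ is invariant under $\rho(N)$, and so under $A$.
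Therefore $W$ is normal in $H_A$.

\begin{lemma}\label{L:KB}
For almost every $x\in\tM$ we have $K_Bx=Wx$.
\end{lemma}

\begin{proof}
Let $x$ be such that $H_Bx$ carries a measure $\nu$ as in Lemma
\ref{L:measure}, and put $O=K_Bx$. Countably many translates of $O$ cover
$H_Bx$, so $\nu(O)>0$. The stabilizer of $O$ in $\Gamma$ lies in $K_BH_B(x)$. By
Proposition \ref{P:orbits}(3), it contains $\Gamma_1$ with finite index. Thus
$0<\nu(\Gamma_1\backslash O)<\infty$.

The group $WK_B(x)$ is the stabilizer in $K_B$ of a point of $W\backslash\tM$,
so it is closed. It has finitely many components and contains $T$. Since
$K_B/T$ is simply connected and nilpotent, $WK_B(x)$ is connected.

Suppose that $WK_B(x)\ne K_B$. Then some surjective homomorphism
$\chi:K_B\to\RR$ vanishes on $WK_B(x)$. It induces a $W$-invariant function
$f:O\to\RR$. The formula
$$m(E)=\nu(\Gamma_1\backslash f^{-1}(E))$$
defines a finite nonzero measure on $\RR$. For $h\in K_B$, the lattices
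$h^{-1}\Gamma_1h$ and $\Gamma_1$ of $W$ have the same covolume, because $\Ad(h)$
is unipotent on $\Lw$. By Lemma \ref{L:covolume},
$$m(E+\chi(h))=\nu\bigl(h^{-1}\Gamma_1h\backslash f^{-1}(E)\bigr)=m(E).$$
So $m$ is translation invariant, which is impossible.
\end{proof}

Let $D$ be the discompact radical of $A$, and from now on let $C$ be the
Zariski closure of $BD$. Then $C$ is normal in $A$, and $A/C$ is compact.

\begin{lemma}\label{L:KC}
For every $x\in\tM$ we have $K_Cx=Wx$.
\end{lemma}

\begin{proof}
Consider a point $x$ such that $K_Bx=Wx$ and such that $H_Ax$ carries a measure
$\nu$ as in Lemma \ref{L:measure}. Almost every point has these properties.
Let $L=H_A(x)$, and let $C_x$ be the Zariski closure of $B\rho(L)$. The group
$B\rho(L)$ is semialgebraic by Proposition \ref{P:orbits}(3). So $C_x$ has Lie
algebra $\Lb+\ad\Ll$.

Since $B$ is normal in $A$, the map $hx\mapsto\rho(h)C_x$ descends to an
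$N$-equivariant map $\Gamma\backslash H_Ax\to A/C_x$. It sends $\nu$ to a
$\rho(N)$-invariant probability measure. By (F5) we get $D\subset C_x$, and
hence $C\subset C_x$. It follows that
$$\Lk_C\subset\Lk_B+\Ll .$$
The fields in $\Ll$ vanish at $x$, so $Wx=K_Bx$ is open in $K_Cx$. As $W$ is
normal in $K_C$, all $W$-orbits in $K_Cx$ are open. By connectedness,
$K_Cx=Wx$.

Thus $K_C$ fixes a dense subset of the Hausdorff space $W\backslash\tM$, and so
it fixes every point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:action}]
(1) Let $x\in\tM$. The stabilizer $W(x)$ is compact, so it lies in $T$ and is
central. Hence the connected nilpotent group $W/W(x)$ acts simply transitively
on $Wx$. An element $g\in N$ maps $Wx$ to $Wgx$ by
$$wx\mapsto(gwg^{-1})\,gx ,$$
which is affine. The fiber of $M\to X$ through the image of $x$ is the quotient
of $Wx$ by its stabilizer in $\Gamma$. This stabilizer acts freely, properly
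and affinely on $Wx$. It contains the cocompact group of translations
$\Gamma_1$, necessarily with finite index. So the fiber is an
infra-nilmanifold, and (1) follows.

(2) By Lemma \ref{L:KC}, $X=\Gamma K_C\backslash\tM$. For $\gamma\in\Gamma$, the
map $h\mapsto[h,\gamma]$ sends the connected group $K_A$ into $H_B$, and hence
into $K_B\subset K_C$. So the closed subgroup $\Gamma K_C$ is normal in $NK_A$.
The Lie group
$$G=NK_A/\Gamma K_C$$
acts continuously on $X$, and $\Iso(M)$ acts on $X$ through a homomorphism to
$G$.

The stabilizers of this action are compact. To see this, let $L=H_A(x)$. The
subgroup $\rho(L)C$ of $A$ is semialgebraic, hence closed. So
$L/(L\cap H_C)\cong\rho(L)C/C$ is compact. By Proposition \ref{P:orbits}(1),
$\Gamma K_C$ has finite index in $H_C$, and $NK_A$ has finite index in $H_A$.
Hence the image of $L\cap NK_A$ in $G$ is compact. This image is the stabilizer
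of the point $\Gamma K_Cx$ of $X$.

Now choose $x$ such that $H_Ax$ carries a measure as in Lemma \ref{L:measure}.
Restrict it to $\Gamma\backslash NK_Ax$, normalize it, and project it to $X$. We
obtain an $\Iso(M)$-invariant probability measure on a homogeneous space of $G$
with compact stabilizers. Take a compact subset of this homogeneous space with
measure greater than $1/2$. It meets each of its $\Iso(M)$-translates. Since
$G$ acts properly on the homogeneous space, the image of $\Iso(M)$ in $G$ has
compact closure $G'$. Averaging a distance on $X$ over $G'$ proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:action}]
(1) If $\Iso(M)$ has a dense orbit, then the compact group $G'$ above has a
dense orbit in $X$, so it is transitive on $X$. Hence $NK_A$ is transitive on
$\tM$.

(2) A topologically mixing isometry of $M$ induces a map of $X$ which is both
topologically mixing and distance-preserving. So $X$ is a point, and Theorem
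\ref{T:action}(1) applies to $M$ itself.
\end{proof}

\begin{thebibliography}{Ze99}

\bibitem[AS]{AS} S. Adams and G. Stuck, \emph{The isometry group of a compact
Lorentz manifold I, II}, Invent. Math. \textbf{129} (1997).

\bibitem[An]{An} J. An, \emph{Rigid geometric structures, isometric actions, and
algebraic quotients}, arXiv:1005.1423.

\bibitem[BG]{BG} O. Baues and F. Grunewald, \emph{Automorphism groups of
polycyclic-by-finite groups and arithmetic groups}, Publ. Math. IH\'ES
\textbf{104} (2006).

\bibitem[Bo]{Bo} A. Borel, \emph{Linear algebraic groups}, 2nd ed., Springer,
1991.

\bibitem[CQ]{CQ} A. Candel and R. Quiroga-Barranco, \emph{Gromov's centralizer
theorem}, Geom. Dedicata \textbf{100} (2003).

\bibitem[DG]{DG} G. D'Ambra and M. Gromov, \emph{Lectures on transformation
groups: geometry and dynamics}, Surveys in Differential Geometry \textbf{1}
(1991).

\bibitem[Da]{Da} S. G. Dani, \emph{On ergodic quasi-invariant measures of group
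automorphism}, Israel J. Math. \textbf{43} (1982).

\bibitem[DM]{DM} L. van den Dries and C. Miller, \emph{Geometric categories and
o-minimal structures}, Duke Math. J. \textbf{84} (1996).

\bibitem[Fr]{Fr} C. Frances, \emph{Isometry group of Lorentz manifolds: a coarse
perspective}, arXiv:2102.09213.

\bibitem[FGH]{FGH} D. Fried, W. Goldman and M. Hirsch, \emph{Affine manifolds
with nilpotent holonomy}, Comment. Math. Helv. \textbf{56} (1981).

\bibitem[Gr]{Gr} M. Gromov, \emph{Rigid transformations groups}, in
G\'eom\'etrie diff\'erentielle (Paris, 1986), Travaux en Cours \textbf{33},
Hermann, 1988.

\bibitem[KN]{KN} S. Kobayashi and K. Nomizu, \emph{Foundations of differential
geometry}, Vol.~I, Interscience, 1963.

\bibitem[Mc]{Mc} B. McKay, \emph{An introduction to Cartan geometries},
arXiv:2302.14457.

\bibitem[Me]{Me} K. Melnick, \emph{A Frobenius theorem for Cartan geometries,
with applications}, arXiv:0812.0624.

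\bibitem[PZ]{PZ} P. Piccione and A. Zeghib, \emph{On the isometry group and the
geometric structure of compact stationary Lorentzian manifolds},
arXiv:1002.0814.

\bibitem[PR]{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number
theory}, Academic Press, 1994.

\bibitem[Ra]{Ra} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups},
Springer, 1972.

\bibitem[Se]{Se} D. Segal, \emph{Polycyclic groups}, Cambridge Univ. Press, 1983.

\bibitem[Sh]{Sh} Y. Shalom, \emph{Invariant measures for algebraic actions,
Zariski dense subgroups and Kazhdan's property (T)}, Trans. Amer. Math. Soc.
\textbf{351} (1999).

\bibitem[Ti]{Ti} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra
\textbf{20} (1972).

\bibitem[Ze98]{Ze98} A. Zeghib, \emph{The identity component of the isometry
group of a compact Lorentz manifold}, Duke Math. J. \textbf{92} (1998).

\bibitem[Ze99]{Ze99} A. Zeghib, \emph{Isometry groups and geodesic foliations of
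Lorentz manifolds I, II}, Geom. Funct. Anal. \textbf{9} (1999).

\bibitem[Zi]{Zi} R. J. Zimmer, \emph{Ergodic theory and semisimple groups},
Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
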